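\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cv}{\mathcal{V}}
\newcommand{\mf}{\mathfrak}
\newcommand{\tw}{\widetilde W}

\begin{document}
\title{Twisted Lie group string topology, Cayley transforms, and the cohomology rings of finite Chevalley groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tezuka conjectured that a finite Chevalley group $\bG(\bF_q)$ and the free loop space $LBG$ have isomorphic mod $\ell$ cohomology rings when $q\equiv 1$ modulo $\ell$ (modulo $4$ if $\ell=2$). In this paper we prove a corrected form of this conjecture. For every simply connected $G$, the two rings are isomorphic as algebras over the Steenrod algebra when $q\equiv 1$ modulo $8$, $27$, or $\ell^2$, according as $\ell=2$, $\ell=3$, or $\ell\ge5$. For every connected $G$, the rings are isomorphic under a congruence whose modulus is linear in the rank. The main tool is a descent theorem from the normalizer of a maximal torus, based on an equivariant form of the Cayley transform. Finally, we show that the original congruence is insufficient for $F_4$ at $3$ and for $E_8$ at $5$. This decides the conjecture for simple, simply connected groups at all primes $\ell\geq5$.
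\end{abstract}

\tableofcontents

\section*{Introduction}

Let $G$ be a connected compact Lie group. The string topology of $BG$, introduced by Chataur and Menichi \cite{CM}, is built from the fiberwise group $G\to LBG\to BG$. Cohen and Klang \cite{CK} formulated it in terms of the parameterized suspension spectrum of this bundle and its fiberwise dual. The purpose of this paper is to apply that point of view to a twisted form of the bundle, and thereby to identify the cohomology rings of finite Chevalley groups.

The twisting comes from arithmetic. Let $\bG$ be the split reductive group over $\bz$ corresponding to $G$. Fix a prime $\ell$, put $k=\bF_\ell$, and take all cohomology with coefficients in $k$. If $q$ is a prime power prime to $\ell$, the Frobenius map induces a self-equivalence $\psi^q$ of the $\ell$-completion of $BG$. By a theorem of Friedlander \cite{Fr}, the space of paths from a variable point $b$ to $\psi^q(b)$ has the cohomology of $B\bG(\bF_q)$. For $q=1$ the same construction gives the free loop space. Tezuka \cite{Te} conjectured that there is a ring isomorphism
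\begin{equation}\label{tezuka}
H^*(B\bG(\bF_q))\cong H^*(LBG)
\end{equation}
whenever $q\equiv1$ modulo $\ell$, or modulo $4$ if $\ell=2$ (see also \cite{Kam1}).

At primes where $G$ has no torsion both sides are easily computed. At torsion primes, the known ring isomorphisms rest on explicit calculations, such as those of Kishimoto and Kono \cite{KK} and Kaji \cite{Kaji} for $G_2$, $F_4$, and $Spin(n)$ with $n\le9$ at the prime $2$. Kameko proved (\ref{tezuka}) additively for spin groups \cite{Kam2}, and for every $G$ after replacing $q$ by a suitable power \cite{Kam1}. The closest earlier work is that of Grodal and Lahtinen \cite{GL}. For semisimple $G$ they made the left side of (\ref{tezuka}) a module over the string topology algebra. They showed that if a certain fundamental class is nonzero, then the two sides have isomorphic \emph{associated graded} rings. They verified this condition for the simply connected classical groups, and in general when $q-1$ is highly divisible by $\ell$.

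Our results concern the rings themselves. The main one is the following.

\begin{theorem}\label{main}
Let $G$ be simply connected. Suppose that $q\equiv 1$ modulo $8$ if $\ell=2$, modulo $27$ if $\ell=3$, and modulo $\ell^2$ if $\ell\geq5$. Then there is an isomorphism of $H^*(BG)$-algebras
$$H^*(B\bG(\bF_q))\cong H^*(LBG)$$
which commutes with all Steenrod operations. If $\ell=3$ and $G$ has no factor of type $E$, it suffices that $q\equiv1$ modulo $9$.
\end{theorem}

Without the hypothesis on $\pi_1G$ we have a congruence that depends on the rank.

\begin{theorem}\label{general}
Let $G$ be any connected compact Lie group of rank $r\geq1$, and let $n>r$ be a power of $\ell$. If $q\equiv1$ modulo $\ell n$ (modulo $4n$ if $\ell=2$), there is an isomorphism (\ref{tezuka}) of $H^*(BG)$-algebras. If $q\equiv1$ modulo $n^2$ (modulo $2n^2$ if $\ell=2$), it can be chosen to commute with all Steenrod operations.
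\end{theorem}

Tezuka's congruence does have to be strengthened, even if Steenrod operations are ignored.

\begin{theorem}\label{sharp}
Let $G$ be simple and simply connected, and let $q\equiv1$ modulo $\ell$. Assume that $\ell\geq5$, or that $\ell=3$ and $G$ is not of type $E$. Then the two sides of (\ref{tezuka}) fail to be isomorphic as graded rings exactly when $(G,\ell)$ is $(F_4,3)$ or $(E_8,5)$ and $q\not\equiv1$ modulo $\ell^2$.
\end{theorem}

\noindent{\bf Comments:}
\begin{enumerate}
\item At torsion primes our proofs compute neither side of (\ref{tezuka}). They show, for example, that $E_8(\bF_9)$, $E_8(\bF_{17})$, and $LBE_8$ have isomorphic mod $2$ cohomology algebras over the Steenrod algebra.
\item We do not determine whether $27$ can be lowered for groups of type $E$. Nor do we treat $q\equiv5$ modulo $8$ for groups with $2$-torsion.
\end{enumerate}

The twisted bundle is a fiberwise torsor under $LBG$, so a section would identify the two. In section 1 we observe that a section of its fiberwise chains will do instead, provided it is compatible with the diagonal. In section 2 we construct such ``virtual'' sections over the normalizer $N$ of a maximal torus. The main difficulty is to pass from $N$ to $G$, because the transfer is not multiplicative. In section 3 we prove that any two maximal tori invariant under an $\ell$-toral group are connected by equivariant Cayley transforms. This gives a criterion for a virtual section to extend unchanged from $N$ to $G$. In section 4 we verify the criterion and prove Theorems \ref{main} and \ref{general}. Theorem \ref{sharp} is proved in section 5.

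\section{Virtual fixed points and the twisted adjoint bundle}

In this section we reduce the construction of (\ref{tezuka}) to a problem about compact Lie groups in which $q$ no longer appears.

\begin{definition}
Let $H$ be a compact Lie group and $X$ an $H$-space. Put
$$\cs_H(X)=\pi_0\,(Hk\wedge X_+)^{hH}.$$
A \emph{virtual fixed point} is a class $\phi\in\cs_H(X)$ that maps to $1\in\cs_H(pt)=k$. It is \emph{multiplicative} if its image under the diagonal is $\phi\times\phi\in\cs_H(X\times X)$.
\end{definition}

Thus $\cs_H(X)$ is the twisted cohomology of $BH$ represented by the fiberwise chains of $X_{hH}\to BH$. It has restriction maps, conjugation maps, and Becker--Gottlieb transfers.

\begin{definition}
A closed subgroup $\Gamma\subset H$ \emph{detects} $H$ if $\pi_*M^{hH}\to\pi_*M^{h\Gamma}$ is injective for every $Hk$-module spectrum $M$ with an action of $H$.
\end{definition}

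Detection is transitive. By the transfer, it holds if $\chi(H/\Gamma)$ is prime to $\ell$. It holds if $H/\Gamma$ has a virtual fixed point, since then $M\to Map(H/\Gamma_+,M)$ splits equivariantly. By integration along the fiber, it also holds if $H$ is connected, $H/\Gamma$ is oriented, and some class in $H^*(B\Gamma)$ has nonzero integral over $H/\Gamma$.

We take $G\subset\bG(\mathbb C)$ to be the standard compact form. Let $T$ be its standard maximal torus, with normalizer $N$, Weyl group $W$, and cocharacter lattice $Y$. Let $\tw=N\cap\bG(\bz)$ be the Tits group. It is an extension of $W$ by $T[2]$, and it contains the standard lifts $n_\alpha$ of the reflections. For even $n$ put $\Gamma_n=T[n]\,\tw$.

Fix an integer $m=2\ell^a$ with $a\geq1$, and with $a\geq2$ if $\ell=2$. Consider the discrete group and the $G$-space
$$\Delta=G\cap\bG(\bz[\mu_m,1/\ell]),\qquad X=G\times_\Delta E\Delta .$$
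Note that $\Gamma_m\subset\Delta$ and that $X_{hG}\simeq B\Delta$. If $H\subset G$ is closed and $\Gamma\subset H\cap\Delta$ is finite, the $H$-maps $H/\Gamma\xleftarrow{\simeq}H\times_\Gamma E\Delta\to X$ give a homomorphism
\begin{equation}\label{push}
\cs_H(H/\Gamma)\to\cs_H(X).
\end{equation}
These homomorphisms are compatible with inclusions of pairs $(H,\Gamma)$ and with conjugation by $\Delta$. When $H=\Gamma$ we denote the image of $1$ by $\delta\in\cs_\Gamma(X)$.

\begin{proposition}\label{reduce}
Let $q\equiv1$ modulo the $\ell$-part of $m$, and let $\phi\in\cs_G(X)$ be a virtual fixed point. Then $\phi$ determines an isomorphism (\ref{tezuka}) of $H^*(BG)$-modules with the following properties.
\begin{enumerate}
\item If $\phi$ is multiplicative, it is a ring isomorphism.
\item If $\phi$ restricts to $\delta$ on a finite subgroup $\Gamma\subset\Delta$ that detects $G$, it is a ring isomorphism that commutes with all Steenrod operations.
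\end{enumerate}
\end{proposition}

\begin{proof}
Let $B$ be the $\ell$-completion of $BG$, and let $B^{h\psi^q}\to B$ be the fibration of paths from $b$ to $\psi^q(b)$. Friedlander's theorem \cite[Theorem 12.2]{Fr}, \cite{FM} provides a cohomology equivalence $B\bG(\bF_q)\to B^{h\psi^q}$. The passage between characteristics is made by the maps of \'etale homotopy types induced by $\overline\bF_q\leftarrow\mathcal O\hookrightarrow\mathbb C$, where $\mathcal O$ is the ring of Witt vectors of $\overline\bF_q$ \cite[Proposition 8.8]{Fr}.

By the congruence on $q$, the ring $\bz[\mu_m,1/\ell]\subset\mathcal O$ reduces into $\bF_q$. Naturality for the map from the constant $\mathcal O$-group scheme $\Delta$ to $\bG$ shows that $B\Delta\to B\bG(\bF_q)\to B$ is homotopic to the map induced by $\Delta\subset G$.

Let $\ce$ and $\cl$ be the pullbacks of $B^{h\psi^q}$ and $LB$ to $BG$. Their cohomology rings are the two sides of (\ref{tezuka}), and we have just obtained a map $X_{hG}\to\ce$ over $BG$. Write $C^*(\ce)$ and $C^*(\cl)$ for the fiberwise cochains, which are parameterized $Hk$-algebras over $BG$. The image of $\phi$ is a unital map $\phi:C^*(\ce)\to Hk$. Concatenation of paths $\cl\times_{BG}\ce\to\ce$ then defines
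$$\Theta:C^*(\ce)\longrightarrow C^*(\cl)\wedge_{Hk}C^*(\ce)\xrightarrow{1\wedge\phi}C^*(\cl).$$
The fibers of $\ce$ are connected, so over a point of $BG$ the class $\phi$ is the class of a point. There $\Theta$ is induced by a translation. Hence $\Theta$ is an equivalence, and taking sections gives (\ref{tezuka}).

In case 1, the map $\phi$ preserves products up to homotopy, and so does $\Theta$. In case 2, the restriction of $\phi$ to $B\Gamma$ comes from an actual section of $\ce$. So over $B\Gamma$ the map $\Theta$ is induced by a map of spaces $\cl|_{B\Gamma}\to\ce|_{B\Gamma}$. Since $H^*(\cl)\to H^*(\cl|_{B\Gamma})$ is injective, $\Theta$ preserves products and Steenrod operations.
\end{proof}

\section{Acyclic ideals and virtual fixed points on tori}

We next construct virtual fixed points for subgroups of $N$, in a form that makes them easy to compare.

For a lattice $L$, let $R_L=k[B_\bullet L]$ be the group algebra of its simplicial bar construction. This simplicial commutative ring is a natural model for the chains on the torus $L_\br/L$. Let $I_L$ be its augmentation ideal. If $L'\subset L$, we use the same name for an ideal of $R_{L'}$ and for the ideal it generates in $R_L$. If $n$ is a power of $\ell$, then $[n\lambda]-1=([\lambda]-1)^n$, so that
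\begin{equation}\label{frob}
I_{nL}\subset I_L^n .
\end{equation}
A simplicial ideal is \emph{acyclic} if its homotopy groups vanish.

\begin{lemma}\label{acyclic}
Let $L$ have rank $r$. The following ideals of $R_L$ are acyclic.
\begin{enumerate}
\item The ideal $I_L^n$, if $n>r$.
\item The ideal $I^{(n)}_{L,L'}=\sum_{i+\ell j\geq n}I_L^iI_{L'}^j$, if $\ell L\subset L'\subset L$, $[L':\ell L]=\ell^s$, and $n>r+(\ell-1)s$.
\item The ideal $\sum J_i$, if $L=\bigoplus L_i$ and each $J_i\subset R_{L_i}$ is acyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $L=\bz$. By the d\'ecalage isomorphism of Quillen \cite[I.4.3.2.1]{Il},
$$I^n/I^{n+1}=\mathrm{Sym}^n(B_\bullet k)\simeq(\Lambda^nk)[n],$$
which is acyclic for $n\geq2$. Also $I\to I/I^2$ is an equivalence, since it is an isomorphism on $\pi_1$ and both sides have no other homotopy. Hence $I^n$ is acyclic for all $n\geq2$.

For part 2, choose a basis $b_i$ of $L$ such that $b_1,\dots,b_s,\ell b_{s+1},\dots,\ell b_r$ is a basis of $L'$. Then $I^{(n)}_{L,L'}$ is the sum of the ideals $\bigotimes_i I_{\bz b_i}^{a_i}$ with $\ell\sum_{i\le s}a_i+\sum_{i>s}a_i\geq n$. In each of these some $a_i$ is at least $2$. The ideal therefore has a finite filtration whose quotients are tensor products with an acyclic factor. Part 1 is the case $s=0$. Part 3 holds because $R_L/\sum J_i=\bigotimes R_{L_i}/J_i$.
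\end{proof}

Suppose that a finite group $Q$ acts on lattices $\Lambda\subset L$, and that $J\subset R_L$ is a $Q$-invariant acyclic ideal containing $I_\Lambda$. The simplicial group $B_\bullet\Lambda\rtimes Q$ acts on $R_L/J\simeq R_L$ and fixes the element $1\in R_L/J$. This element defines a virtual fixed point $\phi_J$ for the affine action of $(\Lambda_\br/\Lambda)\rtimes Q$ on $L_\br/L$. The construction is natural in $(Q,\Lambda,L,J)$. It takes the sum of ideals in Lemma \ref{acyclic}(3) to the cross product.

From now on we normalize the exponential map of $T$ by
$$\exp:\mf t=Y_\br\to T,\qquad y\mapsto e^{2\pi i y/m},$$
so that $\exp(Y)=T[m]$.

\begin{definition}
A \emph{datum} $(H,\Gamma,L,J)$ consists of
\begin{itemize}
\item a closed subgroup $H\subset N$, with Lie algebra $\mf h$, and a subgroup $\Gamma\subset H\cap\Gamma_m$ with $H=H^0\Gamma$;
\item a $\Gamma$-invariant lattice $L\subset Y\cap\mf h$ containing $\Lambda(\Gamma)=\{y\in\mf h:\exp y\in\Gamma\}$;
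\item a $\Gamma$-invariant acyclic ideal $J\subset R_L$ containing $I_{\Lambda(\Gamma)}$.
\end{itemize}
One datum is \emph{contained} in another if each of its four entries is.
\end{definition}

Given a datum, $H$ acts on $H/\exp(L)\Gamma=\mf h/L$ through the homomorphism
$$H\to(\mf h/\Lambda(\Gamma))\rtimes\pi_0H,\qquad \exp(y)\gamma\mapsto(y,[\gamma]).$$
We denote the image of $\phi_J$ under (\ref{push}) by $[H,\Gamma,L,J]\in\cs_H(X)$.

\begin{lemma}\label{data}
These virtual fixed points have the following properties.
\begin{enumerate}
\item If one datum is contained in another, its class is the restriction of the class of the other. In particular $[H,\Gamma,L,J]$ restricts to $\delta$ on $\Gamma$.
\item If an element of $\Delta$ conjugates one datum to another, it does the same to their classes.
\item The class $[H,\Gamma,L,I_L^n]$ is multiplicative if $n>2\dim H$.
\item Suppose that $\Gamma'\subset\Gamma$, that $H=H^0\Gamma'$, and that some invariant acyclic ideal of $R_{\Lambda(\Gamma)}$ contains $I_{\Lambda(\Gamma')}$. Then $\Gamma$ detects $H$.
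\end{enumerate}
\end{lemma}

\begin{proof}
Parts 1 and 2 are naturality, and $\delta$ is the class of $(\Gamma,\Gamma,0,0)$. In part 3 the ideal $I^n_{L\oplus L}$ is acyclic. It contains the images of $I_L^n$ under the diagonal and under both inclusions $L\to L\oplus L$. So the diagonal image of $\phi_J$ and the product $\phi_J\times\phi_J$ are both equal to the class that it defines. In part 4 the construction gives a virtual fixed point of $H/\Gamma$.
\end{proof}

\section{Cayley transforms and descent from the normalizer of a maximal torus}

Our aim in this section is a criterion for a class in $\cs_N(X)$ to extend to $G$.

Let $\zeta=e^{2\pi i/\ell}$. Let $\mathbf f\in SU(\ell)$ be the Fourier matrix $(\zeta^{ij})$, multiplied by $i/\sqrt2$ if $\ell=2$, and divided by the quadratic Gauss sum with the appropriate sign if $\ell$ is odd. Its entries lie in $\bz[\mu_m,1/\ell]$. It normalizes the Heisenberg group $\mathbf H\subset SU(\ell)$. For odd $\ell$ this is generated by $\mathrm{diag}(1,\zeta,\dots,\zeta^{\ell-1})$ and the cyclic permutation matrix, and for $\ell=2$ it is the standard quaternion group.

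\begin{definition}
Two maximal tori of $G$ form a \emph{Cayley pair} if they lie in a closed connected subgroup $K$, and some isomorphism $K/Z(K)\cong PU(\ell)^s$ takes them to the diagonal torus and to its conjugate by $(\mathbf f,\dots,\mathbf f)$.
\end{definition}

Recall that an $\ell$-toral group is an extension of a finite $\ell$-group by a torus. When $P$ has order $2$, the next theorem amounts to the classical fact that the Cartan subalgebras of a real semisimple Lie algebra are connected by Cayley transforms \cite{Su}. We use it as one uses Alperin's fusion theorem for finite groups.

\begin{theorem}\label{cayley}
Let an $\ell$-toral group $P$ act on $G$ by automorphisms. Any two $P$-invariant maximal tori are joined by a finite chain of $P$-invariant maximal tori, in which consecutive terms either are conjugate under $(G^P)^0$ or form a Cayley pair.
\end{theorem}

\begin{proof}
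We use two standard facts. First, invariant maximal tori exist, because $\chi((G/N)^P)\equiv\chi(G/N)=1$ modulo $\ell$. Second, if $z$ is an automorphism of finite order, the centralizer of a maximal torus of $(G^z)^0$ is a maximal torus of $G$ \cite[\S5.3]{Bou}.

We argue by induction on $\dim G$. We may divide by the center. If $P$ has several orbits on the set of simple factors, we move the torus in one orbit at a time. If $P$ is transitive, and $P_1$ is the stabilizer of a factor $G_1$, then $P$-invariant tori of $G$ correspond to $P_1$-invariant tori of $G_1$, and chains in $G_1$ induce chains in $G$. So we may assume that $G$ is simple and adjoint, and that $1\neq P\subset\mathrm{Aut}(G)$.

Choose a central element $z\in P$ of order $\ell$. If $P\cap G\neq1$ we choose it in $G$. Otherwise $P$ embeds in $\mathrm{Out}(G)\subset S_3$, and $P=\langle z\rangle$. Among the tori joined to a given one, choose $T$ so that $S=(T^z)^0$ has the largest dimension. We claim that $C_G(S)=T$.

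Let $G'$ be any proper, closed, connected, $P$-invariant subgroup containing $T$. By induction, $T$ is joined to the centralizer in $G'$ of a $P$-invariant maximal torus of $(G'^z)^0$. By maximality, $S$ is itself a maximal torus of $(G'^z)^0$. Therefore
\begin{equation}\label{cent}
C_{G'}(S)=T.
\end{equation}
If $S\neq1$, the claim follows by taking $G'=C_G(S)$.

Suppose that $S=1$. Since $P$ acts on $T[\ell]$ through a finite $\ell$-group, it fixes an element $t$ of order $\ell$. Taking $G'=C_G(t)^0$ in (\ref{cent}) shows that $t$ is regular. The order of a regular element is at least the Coxeter number $h$ \cite{Ko}, so $h\le\ell$. On the other hand, $z$ induces an automorphism of order $\ell$ of the root system. The only irreducible root system with both properties is $A_{\ell-1}$. Thus $G=PU(\ell)$, and in suitable coordinates $T$ is diagonal and $z$ is the cyclic permutation matrix. But then $T$ and the $P$-invariant torus $C_G(z)^0$ form a Cayley pair, contrary to maximality. This proves the claim.

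If $z\in G$, the claim gives $z\in T$. So every invariant torus is joined to one in the proper subgroup $C_G(z)^0$, and we finish by induction. If $z\notin G$, the claim shows that $T$ is the centralizer of a maximal torus of $(G^P)^0$. All such centralizers are conjugate under $(G^P)^0$.
\end{proof}

We now put Cayley pairs in a standard form. Let $\Sigma$ be a closed subsystem of type $(A_{\ell-1})^s$ of the root system of $G$, and let $K\supset T$ be the corresponding subgroup. Let $S=Z(K)^0$, with Lie algebra $\mf s$. The factors of $\Sigma$ give homomorphisms $\iota_j:SU(\ell)\to K$ defined over $\bz$. Let $W^+$ be the stabilizer in $W$ of the positive roots of $\Sigma$, and let $Q$ be a Sylow $\ell$-subgroup of its preimage in $\tw$.

The group $Q$ permutes the $\iota_j$ up to automorphisms of $SL_\ell$ over $\bz$ that preserve the diagonal and triangular subgroups. These automorphisms form a $2$-group. So for odd $\ell$ we may choose the $\iota_j$ to be permuted exactly. For $\ell=2$ these automorphisms are conjugations by elements of $\mathbf H$. In both cases
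$$f=\prod_j\iota_j(\mathbf f)\in\Delta\qquad\text{normalizes}\qquad \Pi=\Big(\prod_j\iota_j(\mathbf H)\Big)Q\subset\Gamma_{2\ell},$$
and $f$ centralizes $S$. Every Cayley pair is conjugate to $(T,fTf^{-1})$ for some $\Sigma$, because complex conjugation preserves the standard pair in $PU(\ell)$.

\begin{lemma}\label{index}
The subgroup $S\Pi$ has finite index prime to $\ell$ in $N\cap fNf^{-1}$.
\end{lemma}

\begin{proof}
The tori $T$ and $fTf^{-1}$ generate $K$, so $N\cap fNf^{-1}$ normalizes $K$. The image of $Q$ in $N_G(K)/K\cong W^+$ is a Sylow subgroup, and $S\Pi$ contains $Z(K)$. It remains to consider each factor $PU(\ell)$. There the two tori meet trivially, so the intersection of their normalizers embeds in $S_\ell\times S_\ell$. The image of $\mathbf H$ has order $\ell^2$ and is therefore a Sylow subgroup.
\end{proof}

\begin{proposition}\label{descent}
Let $\phi\in\cs_N(X)$ be a virtual fixed point. Suppose that for every $\Sigma$, the restriction of $\phi$ to $S\Pi$ is the class of a datum of the form $(S\Pi,\Pi,L,J)$. Then $\phi$ extends to $G$. The extension is multiplicative if $\phi$ is.
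\end{proposition}

\begin{proof}
By conjugation, $\phi$ defines a class $\phi_{T'}$ on the normalizer of each maximal torus $T'$. The element $f$ fixes the datum $(S\Pi,\Pi,L,J)$. By Lemmas \ref{data}(2) and \ref{index}, the classes of a Cayley pair therefore agree on the intersection of their normalizers.

If $P\subset G$ is $\ell$-toral, the connected group $C_G(P)^0$ acts trivially on $\cs_P(X)$. So by Theorem \ref{cayley}, the restriction of $\phi_{T'}$ to $P$ is the same for all $P$-invariant $T'$. A maximal $\ell$-toral subgroup of a compact Lie group detects it, since the quotient has Euler characteristic prime to $\ell$. Hence $\phi$ and $g\cdot\phi$ agree on $N_g=N\cap gNg^{-1}$ for every $g\in G$.

Feshbach's double coset formula \cite{Fe}, \cite[IV.6]{LMS} states that there are finitely many $g_i\in G$ and $a_i\in\bz$ such that
$$\mathrm{res}^G_N\,\mathrm{tr}_N^G\,x=\sum_i a_i\,\mathrm{tr}^N_{N_{g_i}}\big((g_i\cdot x)|_{N_{g_i}}\big)$$
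in any equivariant cohomology theory. For $x=\phi$ the right side is $\sum a_i\chi(N/N_{g_i})\,\phi$. Taking $x=1$ in ordinary cohomology shows that the coefficient is $\chi(G/N)=1$. So $\mathrm{tr}_N^G\phi$ extends $\phi$. Multiplicativity can be tested on $N$, because $N$ detects $G$.
\end{proof}

\section{The ring isomorphisms}

We now prove Theorems \ref{main} and \ref{general}. That the quadruples below are data always follows from (\ref{frob}) and Lemma \ref{acyclic}. We compare their classes by Lemma \ref{data}(1).

\subsection{Arbitrary connected groups}\label{arb}

\begin{proof}[Proof of Theorem \ref{general}]
Take $m=2\ell n$ for the first statement and $m=2n^2$ for the second. Since $\Lambda(\Gamma_{m/n})=nY$, we may define
$$\phi=[N,\Gamma_{m/n},Y,I_Y^n].$$
We have $\Pi\subset\Gamma_{2\ell}\subset\Gamma_{m/n}$. Hence $(S\Pi,\Pi,Y\cap\mf s,I_{Y\cap\mf s}^n)$ is a datum contained in this one, and $\phi$ extends to $G$ by Proposition \ref{descent}.

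Also $\phi=[N,\tw,Y,I_Y^{\ell n}]$, which is multiplicative because $\ell n>2r$. If $m=2n^2$, then $\phi$ restricts to $\delta$ on $\Gamma_{2n}$. This group detects $N$ by Lemma \ref{data}(4), since $\Lambda(\tw)=n\Lambda(\Gamma_{2n})$. Both statements now follow from Proposition \ref{reduce}.
\end{proof}

\subsection{Groups without torsion}\label{free}

For Theorem \ref{main} we may assume, by the K\"unneth theorem, that $G$ is simple. We first recall the known case in which $H^*(G;\bz)$ has no $\ell$-torsion, using the twisted suspension of \cite{KK}.

Here $H^*(BG;\bz_\ell)$ is polynomial on classes $c_i$ of even degree, and $\psi^q$ acts by $q^j$ in degree $2j$. Let $M$ be the mapping torus of $\psi^q$. If $q\equiv1$ modulo $\ell$, the Wang sequence identifies $H^{even}(M)$ with $H^*(BG)$. Pulling back along the evaluation $S^1\times B^{h\psi^q}\to M$ and integrating over $S^1$ gives a derivation
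$$\sigma:H^*(BG)\to H^{*-1}(B^{h\psi^q}).$$
It commutes with the reduced powers, or with the even squares if $\ell=2$. If $q\equiv1$ modulo $\ell^2$, the construction lifts modulo $\ell^2$, so that $\beta\sigma=0$. For $\ell=2$ this implies $\sigma(c_i)^2=0$.

The $\sigma(c_i)$ restrict to exterior generators of $H^*(G)$. By the Leray--Hirsch theorem the cohomology ring is $H^*(BG)\otimes\Lambda(\sigma(c_i))$, for $q$ as well as for $1$. This proves Theorem \ref{main} in this case. For odd $\ell$ it also gives a ring isomorphism for all $q\equiv1$ modulo $\ell$.

By \cite{Bo}, the remaining cases are $F_4$, $E_6$, $E_7$, $E_8$ at $3$, the group $E_8$ at $5$, and $Spin(n)$ for $n\geq7$ together with all exceptional groups at $2$.

\subsection{Odd torsion primes}

\noindent{\bf Type $E$ at $3$.} Take $m=54$ and $n=9$. The class $\phi$ of section \ref{arb} extends to $G$, and it remains to find a detecting subgroup on which it is $\delta$.

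A Sylow $3$-subgroup $Q'\subset\tw$ preserves a subsystem of type $A_2^3$ in $E_6$ and $E_7$, and one of type $A_2^4$ in $E_8$. Let $L=\bigoplus L_i$ be the sum of the coroot lattices of the factors and, for $E_7$, of their rank one orthogonal complement in $Y$. There are at most four summands, and $3Y\subset L$. Put $H=TQ'$ and $\Gamma=\exp(3L)Q'$.

Since $\Lambda(Q')=54Y\subset9L$, we have a datum $(H,Q',L,I_L^9)$. It is contained both in the datum defining $\phi$ and in $(H,\Gamma,L,\sum I^3_{L_i})$. So $\phi$ restricts to $\delta$ on $\Gamma$. By Lemma \ref{data}(4), applied to $Q'\subset\Gamma$ and the ideal $\sum I^3_{3L_i}$, the group $\Gamma$ detects $H$, and hence $G$.

\medskip
\noindent{\bf $F_4$ at $3$ and $E_8$ at $5$.} Here $r=2(\ell-1)$. Take $m=2\ell^2$ and
$$\phi=[N,\tw,Y,I_Y^{\ell^2}].$$
Every nonempty $\Sigma$ consists of one or both factors of a subsystem $A_{\ell-1}\times A_{\ell-1}$, whose subgroup is $K_2=(SU(\ell)\times SU(\ell))/(\bz/\ell)$. Let $L_1,L_2$ be the coroot lattices of the two factors, so that $L=L_1\oplus L_2$ has index $\ell$ in $Y$. Let $L_i'\subset L_i$ be the orthogonal projection of $\ell Y$, and put $L'=L_1'\oplus L_2'$. Then $[L':\ell Y]=\ell$, so $I^{(\ell^2)}_{Y,L'}$ is acyclic, because $\ell^2>3(\ell-1)$.

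Let $H\subset N$ be the stabilizer of $L_1$. Put $\tw_H=\tw\cap H$ and $\Gamma=\exp(\ell L)\tw_H$. We have the following inclusions of data, each with first entry $H$:
$$\big(\tw_H,Y,I_Y^{\ell^2}\big)\subset\big(\tw_H,Y,I^{(\ell^2)}_{Y,L'}\big)\supset\big(\tw_H,L',I^\ell_{L_1'}+I^\ell_{L_2'}\big)\subset\big(\Gamma,L,I^\ell_{L_1}+I^\ell_{L_2}\big).$$
Now $\Pi\subset\Gamma$, and $L\cap\mf s$ is $0$, $L_1$, or $L_2$. So the last datum contains $(S\Pi,\Pi,L\cap\mf s,I^\ell_{L\cap\mf s})$, and $\phi$ extends to $G$.

To find a detecting subgroup, let $C\subset K_2$ be generated by the product of the two cyclic permutation matrices. It makes $Y$ a free $\bz[\zeta]$-module of rank two, say $Y=Y_1\oplus Y_2$. The acyclic ideal $I_{Y_1}^\ell+I_{Y_2}^\ell$ contains both $I_Y^{\ell^2}$ and $I_{\ell Y}$. It follows that $\phi$ restricts to $\delta$ on $T[\ell]C$. Rescaling this ideal in Lemma \ref{data}(4) shows that $T[\ell]C$ detects $TC$. Since $\chi(G/K_2)$ is prime to $\ell$, it remains to show that $TC$ detects $K_2$.

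Let $x_i$ and $y_j$ be the standard weights of the two factors. For some integer $c$ prime to $\ell$, the $x_i+cy_j$ are characters of $T$. Those with $i\neq j$ are the weights of a representation of $TC$. By Cauchy's determinant formula, the antisymmetrization of $\prod_{i\neq j}(x_i+cy_j)$ in the $y_j$ is $\pm c^{\ell(\ell-1)/2}$ times the product of the two Vandermonde determinants. Hence
$$\int_{K_2/T}\ \prod_{i\neq j}(x_i+cy_j)=\pm\, c^{\ell(\ell-1)/2}\,\ell!\,.$$
The integral of this Euler class over $K_2/TC$ is smaller by a factor of $\ell$, and so it is prime to $\ell$. This proves Theorem \ref{main} for odd $\ell$.

\subsection{The prime $2$}

Take $m=8$. Then $\Lambda(\tw)=4Y$, and $\Pi$ is generated by elements of $\tw$ and the elements $\exp(2\beta^\vee)$ for $\beta\in\Sigma$.

Let $T\subset H\subset N$, and let $\cb\subset Y$ be a basis of $\mf t$ which $H$ permutes up to sign. Let $L_\cb$ be its integral span, and put $J_\cb=\sum_{b\in\cb}I^2_{\bz b}$. If $\Lambda(\Gamma)\subset2L_\cb$, we abbreviate $[H,\Gamma,L_\cb,J_\cb]$ to $[H,\Gamma,\cb]$. This class is unchanged when $\Gamma$ is replaced by $\exp(2L_\cb)\Gamma$. If $2Y\subset L_\cb$, we put
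$$\Gamma_\cb=\exp(2L_\cb)(\tw\cap H),\qquad\phi_\cb=[H,\Gamma_\cb,\cb].$$

Call $\cb$ \emph{adapted} to $\Sigma$ if it is $\Pi$-invariant up to sign, and consists of the coroots of $\Sigma$ up to sign together with vectors in $\mf s$. In that case the vectors in $\mf s$ define a datum $(S\Pi,\Pi,L,J)$ contained in that of $\phi_\cb$. So it suffices to find $\phi\in\cs_N(X)$ with the following two properties.
\begin{enumerate}
\item[(a)] For each $\Sigma$, the restriction of $\phi$ to $T\Pi$ is $\phi_\cb$ for an adapted basis $\cb$.
\item[(b)] On some subgroup $H$ of odd index in $N$, the restriction of $\phi$ is a class $\phi_\cb$ for which $\Gamma_\cb$ detects $H$.
\end{enumerate}

For $G_2$ take $\phi=[N,\tw,Y,I_Y^4]$. Each nonempty $\Sigma$ lies in a unique subsystem $A_1\times A_1$, whose stabilizer $H$ has index $3$. Let $\cb$ consist of its two positive coroots, so that $[Y:L_\cb]=2$. The acyclic ideal $I^{(4)}_{Y,L_\cb}$ contains $I_Y^4$ and $J_\cb$, which proves (a). The two elements $n_\beta$ generate a subgroup $\Gamma'$ with $\Lambda(\Gamma')=4L_\cb$, so Lemma \ref{data}(4) proves (b).

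The other groups are treated by a comparison that again takes place in rank two.

\begin{lemma}\label{pairs}
Let $\cb_0=\{2e_1,\dots,2e_r\}\subset Y$ be a basis of $\mf t$ which $H$ permutes up to sign. Suppose that $H$ preserves a set of disjoint pairs $\{i,j\}$ with $e_i+e_j\in Y$. Form $\cb$ from $\cb_0$ by replacing $2e_i,2e_j$ with $e_i\pm e_j$ for each pair. Let $\Gamma\subset\Gamma_8$ satisfy $H=T\Gamma$ and $\Lambda(\Gamma)\subset4L_\cb$. Then $[H,\Gamma,\cb_0]=[H,\Gamma,\cb]$, and $\exp(2L_\cb)\Gamma$ detects $H$.
\end{lemma}

\begin{proof}
For one pair, let $L=\langle e_i+e_j,e_i-e_j\rangle$ and $L'=\langle2e_i,2e_j\rangle$. Then $[L':2L]=2$, and we have acyclic ideals
$$J_{\{2e_i,2e_j\}}\ \subset\ I^{(4)}_{L,L'}\ \supset\ I_L^4\ \subset\ J_{\{e_i\pm e_j\}},$$
the first in $R_{L'}$ and the others in $R_L$. All of them contain $I_{4L}$. Summing over the pairs and the unpaired indices gives a chain of data joining the two classes. The last statement is Lemma \ref{data}(4).
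\end{proof}

For $Spin(n)$, use the standard coordinates $\mf t=\br^r$, in which $Y\subset\bz^r$ is the lattice of vectors with even sum. The Tits group permutes the standard weight vectors $z_{\pm1},\dots,z_{\pm r}$ of $\mathbb C^n$ up to sign, with equal signs on $z_i$ and $z_{-i}$. Let $\Gamma^\flat$ be the subgroup of $N$ that permutes these vectors without signs. Then
$$\Lambda(\Gamma^\flat)=8\bz^r,\qquad \exp(4\bz^r)\Gamma^\flat=\exp(4\bz^r)\tw .$$

For each remaining group, let $\cv$ be the $W$-orbit of subsystems in the following table. The stabilizer of $v\in\cv$ is the Weyl group of $v$, and we let $N_v$ be its preimage in $N$.
$$\begin{array}{c|ccccc}
G&Spin(n)&F_4&E_6&E_7&E_8\\\hline
v&\text{all roots}&B_4&D_5&D_6\times A_1&D_8\\
|\cv|&1&3&27&63&135
\end{array}$$
The factor of type $B$ or $D$ in $v$ provides coordinates $e_i$. For $E_6$ and $E_7$ we complete them by letting $2e_r$ generate the orthogonal complement of that factor in $Y$. Let $\Gamma_v$ be generated by the image of $\Gamma^\flat$ and, for $E_7$, the element $n_\alpha$ of the factor $A_1$. Then $\Lambda(\Gamma_v)\subset8\bz^r+8Y$.

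The roots outside $v$ are of the form $(\pm\frac12,\dots,\pm\frac12)$ for $E_6$ and $E_8$, and of the form $(\pm\frac12,\dots,\pm\frac12,\pm1)$ for $E_7$. So the conditions $e_i+e_j\in Y$ and $\Lambda(\Gamma_v)\subset4L_\cb$ hold for the following sets of pairs, which we call \emph{admissible}:
\begin{itemize}
\item any set of disjoint pairs, for $Spin(n)$ and $F_4$;
\item any perfect matching of $\{1,\dots,6\}$, for $E_6$ and $E_7$;
\item any perfect matching of $\{1,\dots,8\}$, for $E_8$.
\end{itemize}
In particular $2Y\subset L_\cb$ in these cases.

Define $\phi_v=[N_v,\Gamma_v,\cb_0]$. The group $\exp(4\bz^r)\Gamma_v$ is generated by $\exp(4\bz^r)$ and the $n_\alpha$ with $\alpha\in v$. So $\phi_v$ depends only on $v$, and $\tw$ permutes these classes. If $T\subset H\subset N_v$ preserves an admissible set of pairs with basis $\cb$, Lemma \ref{pairs} gives
\begin{equation}\label{frame}
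\phi_v|_H=\phi_\cb,\qquad\text{and $\Gamma_\cb$ detects $H$.}
\end{equation}

\begin{lemma}\label{weyl}
The classes $\phi_v$ are the restrictions of a single class $\phi\in\cs_N(X)$.
\end{lemma}

\begin{proof}
Since $|\cv|$ is odd, the double coset formula reduces us to showing that $\phi_v=\phi_{v'}$ on any $H\subset N_v\cap N_{v'}$ that contains $T$ with $H/T$ a $2$-group.

Call $v$ and $v'$ \emph{adjacent} if $v\cap v'$ has type $D_4$, $D_4$, $D_4\times A_1^3$, $D_4^2$ for $G=F_4,E_6,E_7,E_8$ respectively. For $F_4$ any two distinct elements are adjacent. In type $E$, each $v$ is the set of roots that pair evenly with a vector $y$. For $E_6$ and $E_8$ this $y$ is a nonzero singular vector of the quadratic space $Y/2Y$, and for $E_7$ it is a root up to sign. Adjacency is orthogonality modulo $2$. Two nonadjacent elements therefore have $5$, $15$, or $35$ common neighbors. These numbers are odd, so $H$ fixes a common neighbor. We may thus assume that $v$ and $v'$ are adjacent.

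Now $v\cap v'$ contains $3$ or $9$ maximal sets of orthogonal roots, counted up to sign, and $H$ preserves one of them. It determines admissible matchings for $v$ and for $v'$, with bases $\cb$ and $\cb'$. Except for $E_6$ we have $\cb=\cb'$ up to sign, and (\ref{frame}) finishes the proof.

For $E_6$, the two bases share four roots $\beta_i$. The other two vectors of each form a basis of the orthogonal complement $L_0$ of $D_4$ in $Y$. The group $H$ fixes the two lines orthogonal to $v$ and $v'$ pointwise. So it acts trivially on $L_0$, and $H/T\subset W(D_4)$. Let $\Gamma$ be the intersection of $H$ with the group generated by the $n_\alpha$ for $\alpha\in D_4$. Then
$$\Lambda(\Gamma)=4\bz D_4+8Y\subset2\langle\beta_1,\dots,\beta_4\rangle\oplus4L_0 .$$
Hence $(H,\Gamma,L_\cb,\sum I^2_{\bz\beta_i}+I^4_{L_0})$ is a datum. It is contained in the data of both $\phi_\cb$ and $\phi_{\cb'}$.
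\end{proof}

We check that this $\phi$ has the two required properties. The number of admissible matchings of maximal size is odd. So a Sylow $2$-subgroup of $N_v/T$ preserves one, and (\ref{frame}) gives (b).

For (a) we need a $\Pi$-invariant $v$ and a $\Pi$-invariant admissible set of pairs whose basis is adapted to $\Sigma$. For $Spin(n)$, the system $\Sigma$ consists of long roots supported on disjoint pairs of indices, and at most one short root up to sign. We use these pairs. For $F_4$, there are three elements of $\cv$ containing $\Sigma$ if it has no short root, and one otherwise. We choose an invariant one and proceed as for $Spin(9)$.

In a simply laced root system the number of maximal orthogonal sets is odd: it is a double factorial of an odd number in types $A$ and $D$, and it is $135$, $135$, $2025$ for $E_6$, $E_7$, $E_8$. Applying this to the roots orthogonal to $\Sigma$, we see that in type $E$ the system $\Sigma$ lies in a $\Pi$-invariant maximal orthogonal set. That set lies in $3$, $7$, or $7$ elements of $\cv$, so it lies in a $\Pi$-invariant one, where it defines the required matching.

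This proves (a), and completes the proof of Theorem \ref{main}.

\section{The necessity of the congruence}

We end by proving Theorem \ref{sharp}. By Theorem \ref{main} and section \ref{free}, we may assume that $(G,\ell)$ is $(F_4,3)$ or $(E_8,5)$ and that $\ell$ divides $q-1$ exactly once. Put $F=\bG(\bF_q)$ and $d=\dim G=2(\ell^3-1)$. Suppose that there is an isomorphism of graded rings $H^*(BF)\cong H^*(LBG)=H^*_G(G)$. We will reach a contradiction.

We use the following facts, which hold both in $G$ and in $\bG(\overline\bF_q)$ \cite{Gr}, \cite{ADL}. The nontoral elementary abelian $\ell$-subgroups form one conjugacy class. Such a subgroup $A$ has rank $3$, is its own centralizer, and has Weyl group $SL_3(\bF_\ell)$. Its nontrivial elements have centralizers of type $A_{\ell-1}\times A_{\ell-1}$. Consequently, if $A=Z\times C$ with $C=\langle c\rangle$ of order $\ell$, the centralizer of $Z$ is $T\rtimes C$, where $T$ is a maximal torus with $T^C=Z$.

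We also use Quillen's stratification theorem \cite{Qu}. The minimal primes of the cohomology of a compact Lie group correspond to the conjugacy classes of maximal elementary abelian subgroups $A$. The polynomial ring $H^*(BA)/\mathrm{nil}$ is finite over the corresponding quotient, of degree the order of the Weyl group of $A$ times a power of $\ell$. For $H^*_G(G)$, the minimal primes correspond to the maximal pairs consisting of an elementary abelian subgroup and a component of its fixed set.

\begin{lemma}\label{element}
There are a nontoral elementary abelian subgroup $A\subset F$ with $N_F(A)/A=SL_3(\bF_\ell)$ and a class $e\in H^d(BF)$ with the following properties. The restriction $e|_A$ is not nilpotent, and $e$ restricts to zero on every maximal elementary abelian subgroup of rank $3$ that is not conjugate to $A$.
\end{lemma}

\begin{proof}
Let $s$ be the inclusion of the identity in $G$, and let $e=s_!(1)\in H^d_G(G)$. It is annihilated by $\ker s^*$, so it is supported on the spectrum of $H^*(BG)$. This has one component of dimension $r>3$ and one of dimension $3$. The second gives a minimal prime $\mf p$ of $H^*_G(G)$, and $e\notin\mf p$, because $s^*e$ is the Euler class of $\mf g$ and the nontoral subgroup has no fixed vector in $\mf g$. The class $e$ vanishes in the localization at every other minimal prime of dimension $3$.

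Transport $e$ and $\mf p$ to $H^*(BF)$, and let $A$ correspond to $\mf p$. A nonnilpotent element of the cohomology of an elementary abelian group is not a zero divisor, so $e$ has the stated restrictions.

The Poincar\'e series of the quotient by $\mf p$ determines the degree in Quillen's theorem. Thus $|N_F(A)/C_F(A)|$ agrees with $|SL_3(\bF_\ell)|$ up to a power of $\ell$. In particular it is even, and it is divisible by the prime $\ell^2+\ell+1$. This prime does not divide $|W|$, so $A$ is nontoral. The proper subgroups of $SL_3(\bF_\ell)$ of order divisible by this prime lie in the normalizer of a Singer cycle, which has odd order. Hence $N_F(A)/A=SL_3(\bF_\ell)$.
\end{proof}

Write $A=Z\times C$. Frobenius acts on the cocharacters of the torus $T$ centralizing $Z$ by $qw$, for some $w$ in the Weyl group. Since it fixes $Z$, we have $w\in C$. Moreover $w$ commutes with the action of $N_F(Z)$, which contains an element inverting $A/Z$. So $w=1$, and $T$ is split. By our assumption on $q$, the Sylow $\ell$-subgroup of $T(\bF_q)$ is
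$$V=T[\ell]\cong(\bz[\zeta]/\ell)^2 .$$
Put $\Gamma=V\rtimes C\subset F$. Note that $Z=V^C\subset(c-1)V$.

For $t\in V$, the group $A_t=Z\times\langle tc\rangle$ is conjugate to $A$ over $\overline\bF_q$, so it is a maximal elementary abelian subgroup. Suppose it is conjugate to $A$ in $F$. Since $SL_3(\bF_\ell)$ is transitive on independent pairs of vectors, the conjugating element can be chosen in $C_F(Z)=T(\bF_q)\rtimes C$. This forces $t\in(c-1)V$. Therefore
$$e|_{A_t}=0\qquad\text{for }t\notin(c-1)V.$$

The polynomial invariants of $SL_3(\bF_\ell)$ have generators of degrees $13,18,24$ for $\ell=3$, and $31,100,120$ for $\ell=5$. So the invariants of degree $\ell^3-1$ are spanned by the product of all nonzero linear forms. Modulo nilpotents, $e|_A$ is a nonzero multiple of this product. Exactly $\ell-1$ of its factors vanish on $Z$, namely the multiples of a generator $u\in H^2(BC)$.

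Pull $e$ back along the multiplication $Z\times\Gamma\to\Gamma$. Apply a linear functional on $H^{d-r}(BZ)$ that kills nilpotents and is nonzero on the product of the remaining factors. We obtain a class $e'\in H^r(B\Gamma)$ which vanishes on $A_t$ for $t\notin(c-1)V$. On $A$ it is a nonzero multiple of $u^{\ell-1}$ modulo nilpotents.

Now let $T$ denote the compact torus with the same lattice, and put $H=T\rtimes C$. We have integration along the fiber $H/\Gamma=T/V$,
$$\textstyle\int:H^*(B\Gamma;M)\to H^{*-r}(BH;M),$$
for every $kC$-module $M$. The fixed points of $A$ on $T/V$ correspond to $H^1(C;V)=V/(c-1)V$, and at the point $t$ the group $A$ maps onto $A_t\subset\Gamma$. So only the base point contributes to the localization formula for $\int e'x$. If $\varepsilon$ is the Euler class of $\mf t$, which is a nonzero multiple of $u^{\ell-1}$, the formula reads
$$\textstyle\varepsilon\cdot\big(\int e'x\big)\big|_A=e'|_A\cdot x|_A\qquad\text{in }H^*(BA;M)[u^{-1}].$$

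Taking $x=1$ gives $e'|_A=\lambda\varepsilon$ with $\lambda\in k^\times$. Next take $M=V$, and let $x\in H^1(B\Gamma;V)$ be the class of the cocycle $tc^i\mapsto t$. Then $\int e'x$ lies in $H^1(BH;V)=H^1(BC;V)$. So $x|_A$ comes from $C$ after inverting $u$. However
$$H^1(BA;V)=H^1(BC;V)\oplus\mathrm{Hom}(Z,V^C),$$
and the second component of $x|_A$ is the identity of $Z$. This component survives the inversion of $u$, because the norm of $C$ acts on $V$ by zero. This contradiction proves Theorem \ref{sharp}. \qed

\end{document}
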